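# Zero-cycles and the Brauer group for quotient varieties $V/G$ over $p$-adic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Chow group $A_0(X)$ of zero-cycles of degree zero on a smooth projective model $X$ of $V/G$, where $G$ is any linear algebraic group over a $p$-adic field $k$ and $V$ is a generically free representation. A conjecture of Colliot-Thélène predicts that $A_0(X)$ is finite, and this was known up to $p$-primary torsion. We prove that the $p$-primary part of $A_0(X)$ is dual to that of $\mathrm{Br}(X)/\mathrm{Br}(k)$, which gives the conjecture for these varieties. For a constant finite group $G$ we determine $A_0(X)$ completely. The central step is the extension of torsors from local fields to certain two-dimensional regular local rings.

## 1 Introduction

Let $k$ be a finite extension of $\mathbb Q_p$ and let $X$ be a smooth projective geometrically connected $k$-variety. We write $A_0(X)\subseteq CH_0(X)$ for the group of classes of degree zero. Evaluating Brauer classes at closed points gives Manin's pairing
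$$CH_0(X)\times \mathrm{Br}(X)\longrightarrow \mathbb Q/\mathbb Z,\qquad (x,\beta)\mapsto \mathrm{inv}_{k(x)}\beta(x).\tag{1}$$
For a curve, Lichtenbaum [Li] proved that (1) identifies $\mathrm{Br}(X)$ with the group of characters of finite order of $CH_0(X)$.

Suppose now that $X$ is rationally connected. Then $\mathrm{Br}(X)/\mathrm{Br}(k)$ is finite, and $A_0(X)$ has finite exponent by [CT3, Prop. 11]. The conjectures of Colliot-Thélène on zero-cycles (see [CT2] and [SS1, Conj. 0.1]) predict that $A_0(X)$ is finite. The prime-to-$p$ part is indeed finite. This was shown in [CT3] for compactifications of connected linear groups. The general case follows from the work of Saito and Sato [SS1] and a theorem of Gabber, see [CT4]. These results leave the $p$-primary part open.

One can ask further whether (1) computes $A_0(X)$. The left kernel is trivial for rational surfaces [CT1], but Parimala and Suresh [PS] found quadric fibrations where it is not. The right kernel is studied by means of regular models in [SS2].

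The closest results concern homogeneous spaces. Merkurjev [Me] computed $A_0(X)$ for tori of dimension at most three, and C-Ramachandran and Hogadi [CH] showed that it vanishes for Severi–Brauer flag varieties over local and global fields. For finite stabilizers, Lucchini Arteche [LA] described the Brauer group and studied its evaluation at tame places. Over number fields, Harpaz and Wittenberg [HW] determined the image of the global zero-cycles in the local ones for arbitrary stabilizers; see also [LW]. Their theorem does not compute the local groups.

We consider the quotients $V/G$ which occur in Noether's problem, with no assumption on $G$ or on $p$.

**Theorem 1.** *Let $G$ be a linear algebraic group over $k$, not necessarily connected. Let $V$ be a generically free representation of $G$ and let $X$ be a smooth projective model of $V/G$. Then $A_0(X)$ is finite, and (1) induces a perfect pairing*
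$$A_0(X)\{p\}\times \big(\mathrm{Br}(X)/\mathrm{Br}(k)\big)\{p\}\longrightarrow \mathbb Q_p/\mathbb Z_p .$$

*Remark 1.* The statement depends only on the stable birational class of $X$. It therefore covers all homogeneous spaces of $\mathrm{GL}_n$ or $\mathrm{SL}_n$ with a rational point. It also covers all tori, since a torus is a quotient of a quasi-trivial one.

*Remark 2.* The proof uses no regular model of $X$. Such a model is not known to exist in general when $G$ is a $p$-group.

For a finite group $G$, let $B_0(G)\subseteq H^2(G,\mathbb Q/\mathbb Z)$ be the Bogomolov multiplier, which consists of the classes vanishing on all abelian subgroups.

**Theorem 2.** *Let $G$ be a constant finite group. Then $A_0(X)$ is a $p$-group, so that a zero-cycle on $X$ is rationally equivalent to zero if and only if it is orthogonal to $\mathrm{Br}(X)$. If $k$ contains the $|G|^2$-th roots of unity, then*
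$$A_0(X)\cong \mathrm{Hom}(B_0(G),\mathbb Q_p/\mathbb Z_p).$$

*Remark 3.* For every prime $\ell$ there are $\ell$-groups with $B_0(G)\neq0$, see [Sa2] and [Bo]. Taking $\ell=p$ gives examples with $A_0(X)\ne0$. Taking $\ell\ne p$ shows that the pairing need not be perfect away from $p$. For general $G$ we make no claim about the prime-to-$p$ part of its left kernel.

Call a field $F\supseteq k$ *small* if it has transcendence degree at most one over $k$. By Lichtenbaum's theorem, a character of finite order of $CH_0(X)$ attaches a Brauer class to each $G$-torsor over a small field. We deduce Theorem 1 from the following classification.

**Theorem 3.** *Let $G$ be a finite $k$-group which satisfies*

(H) *$G$ has $p$-power order, $\Gamma_k$ acts on $G$ through a $p$-group, and $\mu_p\subseteq k$.*

*Then every natural transformation $H^1(F,G)\to \mathrm{Br}(F)[p^n]$ on the category of small fields is induced by a unique class in $H^2(G\rtimes\Gamma_k,\mu_{p^\infty})$.*

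*Remark 4.* Invariants defined on all fields are classified by evaluating them on a versal torsor, see [GMS] and [BM]. That method is not available here, because the field of definition of a versal torsor is in general not small.

Section 2 treats embedding problems. In Section 3 we introduce invariants, reduce to the case (H) and describe the rest of the paper.

**Notations:** We write $\Gamma_F$ for the absolute Galois group of a field $F$, and $F^\times/p^n$ for $F^\times/F^{\times p^n}$. For a discretely valued field $K$ we write $\mathcal O_K$, $\kappa_K$ and $\mathrm{ord}$ for the valuation ring, the residue field and the normalized valuation. We put $\kappa=\kappa_k$. If $F/k$ is finite, $F_f$ is the unramified extension of $F$ of degree $f$.

We put $\mu=\mu_{p^\infty}$ and $M^*=\mathrm{Hom}(M,\mu)$, and $M\{p\}$ is the $p$-primary torsion of $M$. A finite $k$-group is identified with its group of geometric points. Under (H) we fix an isomorphism $\mu_p\cong\mathbb Z/p$ and put $H^1(F)=F^\times/p=\mathrm{Hom}(\Gamma_F,\mathbb Z/p)$.

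## 2 Duality and embedding problems

### 2.1 Quasi-local fields

We call $K\supseteq k$ *quasi-local* if it is henselian for a discrete valuation extending that of $k$, the field $\kappa_K$ is perfect, $\kappa_K\cap\bar\kappa$ is finite, and $\kappa_K\bar\kappa$ is algebraically closed. Finite extensions of $k$ are examples.

The Frobenius of $\kappa_K\cap\bar\kappa$ gives a generator $F_K$ of $\Gamma_{\kappa_K}\cong\hat{\mathbb Z}$. By [Se1, Ch. XIII] there is an isomorphism $\mathrm{inv}_K\colon \mathrm{Br}(K)\to\mathbb Q/\mathbb Z$ which is compatible with corestriction. It sends $\chi\cup z$ to $\mathrm{ord}(z)\chi(F_K)$ when $\chi$ is unramified. We usually omit $\mathrm{inv}_K$ from the notation.

For every finite $p$-primary $\Gamma_K$-module $M$ the pairing
$$H^2(K,M)\times H^0(K,M^*)\longrightarrow \mathbb Q_p/\mathbb Z_p\tag{2}$$
is perfect. Indeed, this holds for modules induced from some $\mu_{p^i}$. Every $M$ has a presentation by sums of such modules, and $H^2(K,-)$ is right exact because $K$ has cohomological dimension two [Se2, II.4.3].

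Fix $n\ge1$, and let $E\subseteq K$ be finite over $k$. We define $\mathcal N_{K/E}\colon K^\times/p^n\to E^\times/p^n$ by
$$\mathrm{inv}_K(\chi\cup z)=\mathrm{inv}_E(\chi\cup\mathcal N_{K/E}z)\qquad\text{for all }\chi\in H^1(E,\mathbb Z/p^n).$$
These maps are transitive in $E$. If $K/E$ is finite, $\mathcal N_{K/E}$ is the usual norm.

### 2.2 Lifting along a central series

Assume (H). By a *splitting field* we mean a finite Galois $p$-extension $k'/k$ which contains $\mu_{|G|}$ and over which $G$ is constant. Fix one, and put
$$\Delta=\mathrm{Gal}(k'/k),\qquad \Pi=G\rtimes\Delta,\qquad |\Pi|=p^d.$$
When $k$ is replaced by a finite extension $E$ we use $k'E$, so that $d$ does not increase.

Let $K$ be quasi-local and let $N\subseteq G$ be normal in $\Pi$. A $G/N$-torsor over $K$ is given by a homomorphism $\rho\colon\Gamma_K\to\Pi/N$ lifting $\Gamma_K\to\Delta$. Let $o(\rho)\in H^2(K,N^{\mathrm{ab}})$ be the obstruction to lifting $\rho$ to $\Pi/[N,N]$. Let $\Psi(\rho)\subseteq H^1(K)$ be the space of characters which factor through the image of $\rho$. It has dimension at most $d$.

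For a subspace $W\subseteq H^1(K)$, let $W^\perp$ be its orthogonal for the cup product. We say that $\rho$ is *$W$-good* if
$$o(\rho)=0\qquad\text{and}\qquad\Psi(\rho)\cap W^\perp=0 .$$
As in the method of Scholz and Reichardt, we will correct each lift so that the next one exists.

**Lemma 2.2.1.** *Suppose that $\dim W/(W\cap W^\perp)>2d$ and that $\rho$ is $W$-good. Let $N'\subset N$ be of index $p$ and normal in $\Pi$. Then $\rho$ lifts to $\Pi/N'$, and every lift becomes $W$-good after twisting by a suitable element of $W$.*

*Proof.* The group $N/N'\cong\mathbb Z/p$ is central in $\Pi/N'$. Put $M=N'/[N,N]$ and $\Psi=\Psi(\rho)$. Since $N/N'$ is cyclic, $M$ is the module of $N/N'$-coinvariants of $N'^{\,\mathrm{ab}}$. By (2), for any lift $\rho'$,
$$H^2(K,N'^{\,\mathrm{ab}})\xrightarrow{\ \sim\ } H^2(K,M)\quad\text{if the image of }\rho'\text{ contains }N/N'.\tag{3}$$

As $o(\rho)=0$, there is a lift $\rho_0'$ which lifts further to $\Pi/[N,N]$. Every other lift is a twist $z\rho_0'$ with $z\in H^1(K)$. Its obstruction in $H^2(K,M)$ is $\delta z$, where $\delta$ is the connecting map of $0\to M\to N^{\mathrm{ab}}\to\mathbb Z/p\to0$. The dual connecting map $H^0(K,M^*)\to H^1(K)$ takes values in $\Psi$, because $\ker\rho$ acts trivially on $(N^{\mathrm{ab}})^*$. Hence $\delta$ vanishes on $\Psi^\perp$.

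Since $\Psi\cap W^\perp=0$, we have $W+\Psi^\perp=H^1(K)$. After a first twist we may therefore assume that the given lift $\rho'$ has trivial obstruction in $H^2(K,M)$. This persists under twists by $W_1=W\cap\Psi^\perp$.

Let $H$ be the image of $\rho$ and let $H'$ be its preimage in $\Pi/N'$. If $H'\to H$ does not split, then $N/N'$ lies in the Frattini subgroup of $H'$. In this case $\rho'$ has image $H'$ and $\Psi(\rho')=\Psi$.

Otherwise $H'=H\times\mathbb Z/p$ and $\rho'=(\rho,\psi)$. The image of $W_1$ in $H^1(K)/W^\perp$ has dimension greater than $d$. After a twist by $W_1$ we thus have $\psi\notin\Psi+W^\perp$. Then $\rho'$ has image $H'$ and $\Psi(\rho')=\Psi\oplus\langle\psi\rangle$.

In both cases $\Psi(\rho')\cap W^\perp=0$, and $o(\rho')=0$ by (3). ∎

Now fix a surjection $\nu\colon G\to\mu_{p^n}$. We call $u\in F^\times/p^n$ *liftable* if $u=\nu(x)$ for some $x\in H^1(F,G)$. Liftable elements lie in the subgroup
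$$\mathcal L_F=\mathrm{im}\big(H^1(F,G^{\mathrm{ab}})\to F^\times/p^n\big).$$
These subgroups are compatible with norms. If $F\supseteq k'$, then $\mathcal L_F=F^\times/p^n$, because some homomorphism $\mu_{|G|}\to G$ maps onto $\mu_{p^n}$. We write $\Psi_0$ for the kernel of $H^1(K)\to H^1(Kk')$.

**Lemma 2.2.2.** *Let $K$ be quasi-local and let $u\in K^\times/p^n$.*

*(a) Suppose that $u\in\mathcal L_K$, that $\Psi_0\cap W^\perp=0$ and that $u\notin\Psi_0+W^\perp$ in $H^1(K)$. Then the $\mu_{p^n}$-torsor $\rho_u$ defined by $u$ is $W$-good.*

*(b) Let $E\subseteq K$ be finite over $k$, with $K$ and $Ek'$ linearly disjoint over $E$. Then $u\in\mathcal L_K$ if and only if $\mathcal N_{K/E}u\in\mathcal L_E$.*

*Proof.* Put $M=\ker(\nu)/[G,G]$, so that $\mathcal L_K$ is the kernel of $\delta\colon K^\times/p^n\to H^2(K,M)$.

(a) Since $u\notin\Psi_0$, the image of $\rho_u$ is $\mu_{p^n}\rtimes\mathrm{Gal}(Kk'/K)$. Hence $\Psi(\rho_u)=\Psi_0\oplus\langle u\rangle$. The argument for (3) identifies $o(\rho_u)$ with $\delta u=0$.

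(b) By (2), $\mathcal L_K$ is the orthogonal of the image of $H^0(K,M^*)$ in $H^1(K,\mathbb Z/p^n)$. The same holds over $E$, and $H^0(K,M^*)=H^0(E,M^*)$. ∎

Call a positive integer $f$ *admissible* if $f\equiv1 \pmod{p^n}$. For $F/k$ finite and $f$ admissible we have
$$F_f^\times/p^n=(F^\times/p^n)\times C(F,f),\qquad C(F,f):=\ker\mathcal N_{F_f/F}.$$
The group $C(F,f)$ consists of classes of units and has no non-trivial $\mathrm{Gal}(F_f/F)$-invariant character. Moreover $C(F,f)/p$ has dimension $(f-1)[F:\mathbb Q_p]$. We call an element of $F_f^\times/p^n$ *general* if its component in $C(F,f)$ is not a $p$-th power.

**Corollary 2.2.3.** *We have $\mathcal L_{F_f}=\mathcal L_F\times C(F,f)$. If $f>2d$, every general element of $\mathcal L_{F_f}$ is liftable.*

*Proof.* The first assertion is Lemma 2.2.2 (b). For the second take $K=F_f$ and $W=H^1(K)$, so that $W^\perp=0$. The space $\Psi_0$ comes from $F$, so it does not contain the class of a general element. Apply Lemma 2.2.2 (a), and then Lemma 2.2.1 repeatedly. ∎

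## 3 Invariants and zero-cycles

### 3.1 Invariants on small fields

Let $G$ be a finite $k$-group and put $\mathcal E=G\rtimes\Gamma_k$. An *invariant* of $G$ is a natural transformation $\alpha\colon H^1(F,G)\to\mathrm{Br}(F)$ on small fields which is killed by a power of $p$.

A torsor over $F$ is given by a homomorphism $x\colon\Gamma_F\to\mathcal E$ over $\Gamma_k$. When $F/k$ is finite we call $x$ a *section*. Each $\beta\in H^2(\mathcal E,\mu)$ defines the invariant $x\mapsto x^*\beta$.

**Lemma 3.1.1.** *(a) Let $R$ be a Dedekind $k$-algebra with small fraction field, and let $x\in H^1(R,G)$. Then $\alpha(x)$ lies in $\mathrm{Br}(R)$, and its value at a closed point $c$ is $\alpha(x_c)$.*

*(b) A Brauer class on a smooth $k$-curve which vanishes at all closed points is zero. In particular, an invariant is determined by its values on finite extensions of $k$.*

*Proof.* (a) The field $k(c)$ is algebraic over $k$, so it embeds in the henselization of $R$ at $c$. Over this henselization $x$ is the base change of $x_c$. The claim follows by naturality.

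(b) Let $c$ be a point at infinity, with residue field $L$ and local parameter $z$. On a punctured étale neighbourhood of $c$ the class has the form $\gamma+\chi\cup z$, with $\gamma$ and $\chi$ defined over $L$. Evaluating at the $L$-points near $c$ gives $\chi=0$. So the class extends to the projective curve, and it vanishes by [Li]. ∎

**Lemma 3.1.2.** *Let $\mathcal H\subseteq\mathcal E$ be an open subgroup. The union of the images of the sections $\Gamma_L\to\mathcal H$, for $L/k$ finite, is dense in $\mathcal H$.*

*Proof.* The elements $h\in\mathcal H$ whose image in $\Gamma_\kappa=\hat{\mathbb Z}$ is a non-zero integer are dense. The closed subgroup generated by such an $h$ meets the finite group $G$ trivially. It is therefore contained in an open subgroup of $\mathcal H$ with the same property, and such a subgroup is the image of a section. ∎

**Lemma 3.1.3.** *Let $K$ be small and quasi-local, of ramification index $m$ over $k$. Suppose that $\kappa_K\neq\kappa$ and $\kappa_K\cap\bar\kappa=\kappa$. Let $x\in H^1(K,G)$, and let $\alpha_1,\dots,\alpha_l$ be invariants killed by $p^n$. Then there are a finite extension $L/k$, of ramification index $m$ and admissible residue degree, and $x'\in H^1(L,G)$, such that $\alpha_i(x')=\alpha_i(x)$ in $\mathbb Q/\mathbb Z$ for all $i$.*

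*Proof.* Let $t$ be a uniformizer of $K$. Write $\alpha_i(x)=\chi_i\cup t$ with unramified characters $\chi_i$ of $\Gamma_k$. Choose a finitely generated subfield $F\subseteq K$ over which $x$, $t$ and these equalities are defined, and which contains a unit $y$ with transcendental residue.

The ring $\mathcal O_K\cap F$ is a localization of the integral closure of $\mathcal O_k[y]$ in $F$. We can thus find a regular $\mathcal O_k$-scheme $\mathcal C$ of finite type with function field $F$ and the following properties. The divisor $Z=\{t=0\}$ is a smooth geometrically integral $\kappa$-curve, the special fibre is $mZ$, and $x$ extends over the generic fibre.

By the Weil bound, $Z$ has a closed point $c$ of admissible degree $f$. Complete $t$ to a regular system of parameters $(t,z)$ at $c$. Then $\mathcal O_{\mathcal C,c}/(z)$ is the ring of integers of a field $L$ of the required kind, and $t$ is a uniformizer of $L$. For the specialization $x'$ of $x$, Lemma 3.1.1 gives $\alpha_i(x')=f\chi_i(F_k)=\alpha_i(x)$. ∎

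### 3.2 Reduction to finite $p$-groups

For a smooth projective variety $X$ consider the assertion

(P) *the map $\mathrm{Br}(X)\{p\}\to\mathrm{Hom}(CH_0(X),\mathbb Q_p/\mathbb Z_p)$ is bijective.*

It depends only on the stable birational class of $X$. By the no-name lemma, the stable birational class of $V/G$ does not depend on $V$. We write $X_G$ for any smooth projective model.

**Proposition 3.2.1.** *If (P) holds for $X_G$ whenever $G$ satisfies (H), then Theorem 1 holds.*

*Proof.* The variety $X_G$ is unirational and has a rational point. So (P) gives the perfect pairing, and hence the finiteness of $A_0(X_G)\{p\}$. The prime-to-$p$ part is finite by the results recalled in the introduction. It remains to prove (P) for all $G$.

Let $X'\to X$ be a morphism which has a rational section, or which is generically finite of degree prime to $p$. Then the map in (P) for $X$ is a direct summand of the one for $X'$. In the first case one resolves the section and uses birational invariance. In the second case one uses pull-back and push-forward on both groups. These are adjoint for (1), as one sees by moving zero-cycles into the locus where the morphism is finite étale. In both cases (P) passes from $X'$ to $X$.

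We now find a finite $k$-subgroup $S\subseteq G$ such that $H^1(F,S)\to H^1(F,G)$ is onto for every field $F\supseteq k$, following the idea of [CGR]. Passing to a Levi subgroup and then to the normalizer of a maximal torus [Se2, III.4.3], we may assume that the identity component of $G$ is a torus $T$. By [Br, Th. 1.1] some finite $k$-subgroup $S_0$ maps onto $G/T$. Enlarging it, we may assume $S_0\cap T=T[b]$ for some $b$.

For a $G$-torsor $P$, the variety $P/S_0$ is a torsor under a form of $T/T[b]$. Its class is killed by an integer $c$ depending only on $\dim T$. So $P/S$ has a point for $S=S_0\,T[bc]$, and this $S$ is as required. Applying this to the generic torsor shows that $X_S\to X_G$ has a rational section.

Finally, after an extension of $k$ of degree prime to $p$, the group $S$ has a Sylow $p$-subgroup which is defined over $k$ and satisfies (H). The base change and the passage to this subgroup both give generically finite maps of degree prime to $p$. ∎

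### 3.3 Organization of the manuscript

In Sections 4 to 6 we assume (H). Section 4 constructs torsors over two-dimensional rings, which yield relations between the values of an invariant. In Section 5 these relations are used to determine the invariants which factor through $\nu\colon G\to\mu_{p^n}$. Section 6 proves Theorem 3 by induction on $|G|$, and Section 7 proves Theorems 1 and 2.

## 4 Torsors over two-dimensional rings

We keep $\nu\colon G\to\mu_{p^n}$ and fix a chain of normal subgroups of $\Pi$ from $\ker\nu$ to $1$ with successive quotients of order $p$.

### 4.1 The choice of a Frobenius

Let $\Omega_0$ be the fraction field of the henselization $\kappa[s]^h$ of $\kappa[s]$ at $s=0$. Let $P$ be the maximal pro-$p$ quotient of the fundamental group of $\mathbb A=\mathrm{Spec}\,\kappa[1/s]$.

A polynomial in $1/s$ which has the form $b^p-b$ in $\kappa((s))$ already has this form in $\kappa[1/s]$. Hence $\Gamma_{\Omega_0}\to P$ is surjective, as in the theory of Katz and Gabber [Ka]. We may therefore choose $\phi\in\Gamma_{\Omega_0}$ which induces the Frobenius on $\bar\kappa$ and whose image in $P$ is a Frobenius element at $s=\infty$.

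Let $\Omega$ be the fixed field of $\phi$ in the algebraic closure of $\Omega_0$. It is perfect, $\Omega\cap\bar\kappa=\kappa$, and $\Omega\bar\kappa$ is algebraically closed. Let $S\to\mathbb A$ be the pro-étale cover attached to the closed subgroup $\overline{\langle\phi\rangle}\cong\mathbb Z_p$ of $P$. It has the following properties.

- $\mathcal O(S)\subseteq\Omega$.
- $S$ has a $\kappa$-point above $s=\infty$.
- $H^1(S_{\kappa'},\mathbb Z/p)$ has order $p$ for every finite $p$-extension $\kappa'/\kappa$.

### 4.2 Comparison with the point at infinity

Let $E/k$ be finite with residue degree a power of $p$, and let $\varpi$ be a uniformizer of $E$. Let $K\supseteq E$ be small and quasi-local, with uniformizer $\varpi$ and residue field $\Omega\kappa_E$. Note that $\mathrm{inv}_K$ restricts to $\mathrm{inv}_E$ on $\mathrm{Br}(E)$.

Let $D$ be the henselization of $\mathcal O_E[Y]$ along $(\varpi)$, and let $y\in\mathcal O_K$ be a lift of $1/s$. For a power $Q$ of $p$ we have two homomorphisms
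$$D\to\mathcal O_E,\quad z\mapsto z(0),\qquad\qquad D\to\mathcal O_K,\quad z\mapsto z^*:=z(y^Q).$$

**Proposition 4.2.1.** *Suppose that $Q$ is large in terms of $n$ and the absolute ramification index of $E$. Let $z,z'\in D[1/p]^\times$.*

*(a) We have $\mathcal N_{K/E}(z^*)=z(0)$, and $z^*\cup z'^*=z(0)\cup z'(0)$ for the cup product modulo $p$.*

*(b) Let $\alpha$ be an invariant and let $x\in H^1(E,G)$ satisfy $\nu(x)=z(0)$. Then there is $x'\in H^1(K,G)$ with $\nu(x')=z^*$ and $\alpha(x')=\alpha(x)$.*

*Proof.* Let $D_j$ be the henselization of $\mathcal O_E[Y^{1/p^j}]$ along $(\varpi)$. Identifying $Y$ with $1/s$ on the special fibre, we lift the finite layers of $S_{\kappa_E}$ to finite étale $D_j$-algebras. Let $D_\infty$ be the direct limit over all layers and all $j$. The point of $S$ above $\infty$ gives a homomorphism $D_\infty\to\mathcal O_E$ with $Y\mapsto0$. We claim that it induces an isomorphism
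$$H^2(D_\infty[1/p],\mathbb Z/p)\xrightarrow{\ \sim\ }H^2(E,\mathbb Z/p).\tag{4}$$

The map is split surjective, so it suffices to bound the order of the source by $p$. For a henselian pair, the étale cohomology of a torsion sheaf may be computed on the closed subscheme [Ga]. So the source is computed by the spectral sequence of the sheaves $\mathcal M^q=i^*R^qj_*\mathbb Z/p$ on the special fibre.

At each finite level the scheme is ind-smooth over $\mathcal O_E$. By [BK, Cor. 1.4.1], $\mathcal M^q$ has a finite filtration defined by symbols. Its top quotient is $\Omega^q_{\log}\oplus\Omega^{q-1}_{\log}$, and the others are $\Omega^{q-1}$ or $d\Omega^{q-1}\oplus d\Omega^{q-2}$. The map $D_j\to D_{j+1}$ kills all differential forms of positive degree on the special fibre.

In the limit, $\mathcal M^2$ therefore vanishes, and $\mathcal M^1$ has graded pieces $\mathbb Z/p$ (once) and copies of $\mathcal O$. The special fibre is affine of characteristic $p$, so $H^1(\mathcal O)=0$ and $H^2(\mathbb Z/p)=0$. Only $H^1(S_{\kappa_E},\mathbb Z/p)$ can contribute, and (4) follows.

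By (4), the kernel of $\mathrm{Br}(D_\infty[1/p])\to\mathrm{Br}(E)$ has no $p$-torsion. Thus every $p$-primary Brauer class on $D_\infty[1/p]$ is constant.

Moreover, the $\mu_{p^n}$-torsor $z(Y^Q)$ lifts to a $G$-torsor $\tilde x$ over $D_\infty[1/p]$ with value $x$ at $Y=0$. Indeed, at each step of the chain the obstruction vanishes by (4), and a twist by a class in $H^1(E)$ gives the lift the correct value at $Y=0$. The torsor $\tilde x$ is defined over a finite layer $D'$ above some $D_j$. We may also assume that the classes
$$\alpha(\tilde x),\qquad z(Y^Q)\cup z'(Y^Q),\qquad \chi\cup z(Y^Q)\quad(\chi\in H^1(E,\mathbb Z/p^n))$$
are constant over $D'[1/p]$.

Choose a lift $y_j\in\mathcal O_K$ of $s^{-1/p^j}\in\Omega$. By Hensel's lemma and the inclusion $\mathcal O(S)\subseteq\Omega$, the assignment $Y^{1/p^j}\mapsto y_j$ extends to $D'\to\mathcal O_K$. The image of $Y$ is congruent to $y$ modulo $\varpi$.

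Choose $l$ with $1+\varpi^l\mathcal O_K\subseteq K^{\times p^n}$, and suppose that $p^l\mid Q$. Then the image of $Y^Q$ is congruent to $y^Q$ modulo $\varpi^l$. Hence the image of $z(Y^Q)$ equals $z^*$ in $K^\times/p^n$, and likewise for $z'$. Pulling back to $K$ proves (a) and (b). ∎

### 4.3 A local ring with two branches

Write $\Omega=\bigcup\Omega_i$ as an increasing union of finite extensions of $\Omega_0$. Each $\Omega_i$ has residue field $\kappa$, so its valuation ring is $\kappa[s_i]^h$ for a uniformizer $s_i$. We take $s_0=s$.

Let $R_i$ be the henselization of $\mathcal O_k[s_i]$ at the origin of the special fibre. Define injective local homomorphisms $R_i\to R_{i+1}$ by lifting $s_i\in\kappa[s_{i+1}]^h$ to an element of $s_{i+1}R_{i+1}$.

We fix the following data.

- A power $r\ge1$ of $p$ and an integer $m\ge r$. We put $e=m+r$.
- A totally ramified extension $L/k$ of degree $e$, defined by $T^e-\pi h(T)$. Here $\pi$ is a uniformizer of $k$, and $h\in\mathcal O_k[T]$ satisfies $\deg h<e$ and $h(0)=1$. Every totally ramified extension of degree $e$ arises in this way.
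- A unit $\theta$ of $k_r$ whose residue generates $\kappa_{k_r}$ over $\kappa$. We put $g(T,T')=\mathrm{Norm}_{k_r/k}(T-\theta T')$.
- A power $Q\geq p^n$ of $p$ which is large enough for Proposition 4.2.1 over all extensions of $k$ of ramification index at most $m$.

Put $\sigma=s^{mQ}$, abbreviate $g=g(t,\sigma)$, and define
$$A_i=R_i[t]/\big(t^m g-\pi h(t)\big),\qquad A=\varinjlim A_i .$$
The ring $A_i$ is local and finite free over $R_i$, and $A_i/(s_i)=\mathcal O_L$. So it is henselian and regular of dimension two. We obtain a map $A[1/p]\to L$, which is surjective on units.

The primes of $A_i$ of height one containing $p$ are $(t)$ and $(g)$. Here we use that $g$ is irreducible over $\Omega_i$. Let $K_1$ and $K_2$ be the fraction fields of the henselizations of $A$ at $(t)$ and $(g)$. Both are small and quasi-local.

- $K_1$ has uniformizer $t$, ramification index $m$ and residue field $\Omega$.
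- $K_2$ has uniformizers $g$ and $\pi$, and residue field $\Omega\kappa_{k_r}$. We embed $k_r$ in $K_2$ so that $t/\sigma\equiv\theta$. Then $k_r$ is algebraically closed in $K_2$.

**Lemma 4.3.1.** *For $\gamma\in\mathrm{Br}(A[1/p])$ we have $\mathrm{inv}_L\gamma=\mathrm{inv}_{K_1}\gamma+\mathrm{inv}_{K_2}\gamma$. If two of these three invariants vanish, then $\gamma=0$.*

*Proof.* Let $\chi$ be an unramified character of $\Gamma_k$ and put $c=\chi(F_k)$. The invariants of $\chi\cup t$ at $(L,K_1,K_2)$ are $(c,c,0)$, and those of $\chi\cup g$ are $(rc,0,rc)$. Subtracting such classes, we reduce both assertions to showing that a class which vanishes over $K_1$ and $K_2$ is zero.

For large $i$, such a class comes from a class on $A_i[1/p]$ which is unramified at every prime of height one of $A_i$. By purity in dimension two it lies in $\mathrm{Br}(A_i)=\mathrm{Br}(\kappa)=0$. ∎

We apply Subsection 4.2 to $K_2$, with $E=k_r$ and $y=1/s$. By Hensel's lemma the polynomial equation
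$$\tau^m g(\tau,1)=\pi\,Y^{me}\,h(\tau Y^{-m})$$
has a unique solution $\tau\in D^\times$ with $\tau\equiv\theta \pmod \pi$. The right hand side is divisible by $Y$. By uniqueness,
$$\tau(0)=\theta\qquad\text{and}\qquad t=\sigma\tau^*\ \text{ in }K_2.\tag{5}$$

Let $\mathcal W$ be the kernel of $A[1/p]^\times\to L^\times$, and let $W$ be its image in $H^1(K_2)$. Let $\mathcal W_0\subseteq \mathcal W$ be the subgroup of elements whose image in $K_2$ is $z^*$ for some $z\in D^\times$.

**Lemma 4.3.2.** *The map $\mathcal N_{K_2/k_r}$ sends $\mathcal W_0$ onto the group of classes of units, and $\mathcal W$ onto $k_r^\times/p^n$. Moreover,*
$$\Psi_0\cap W^\perp=0\qquad\text{and}\qquad\dim W/(W\cap W^\perp)\ge[k_r:\mathbb Q_p].$$

*Proof.* Let $c\in\mathcal O_k$, $j\ge1$ and $0\le i<r$. Since $mj>i$, the element
$$1+c\,t^i\sigma^{mj-i}(g/h(t))^j$$
lies in $\mathcal W$. By (5) its image in $K_2$ is $(1+c\pi^j\tau^{i-mj})^*$. By Proposition 4.2.1 its norm is $1+c\pi^j\theta^{i-mj}$. These elements topologically generate the principal units of $k_r$.

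Furthermore, $g/t^r\in\mathcal W$ is a uniformizer of $K_2$, so its norm has valuation $1$ modulo $p^n$. This proves the first assertion. As $\Psi_0$ comes from $k_r$, local duality gives $\Psi_0\cap W^\perp=0$.

By Proposition 4.2.1 (a), the cup product of two elements of $\mathcal W_0$ is the Hilbert symbol of their norms. The units form a hyperplane in $H^1(k_r)$, which has dimension $[k_r:\mathbb Q_p]+2$. So the Hilbert symbol has rank at least $[k_r:\mathbb Q_p]$ on the units. ∎

**Proposition 4.3.3.** *Suppose that $[k_r:\mathbb Q_p]>2d$. Let $x\in H^1(L,G)$, and let $u\in A[1/p]^\times$ be a lift of $\nu(x)$ such that*
$$\mathcal N_{K_2/k_r}(u)\in\mathcal L_{k_r}\qquad\text{and}\qquad u\notin\Psi_0+W^\perp\ \text{ in }H^1(K_2).$$
*Then there are $x_j\in H^1(K_j,G)$, for $j=1,2$, with $\nu(x_j)=u$ and*
$$\alpha(x)=\alpha(x_1)+\alpha(x_2)\qquad\text{for every invariant }\alpha .$$

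*Proof.* For each $N$ in our chain we construct a $G/N$-torsor over $A[1/p]$ which lifts $u$, agrees with $x$ over $L$, and is $W$-good over $K_2$. For $N=\ker\nu$ we take $u$ itself, which is $W$-good by Lemmas 2.2.2 and 4.3.2.

The obstruction to the next step lies in $H^2(A[1/p],\mathbb Z/p)$. This group equals $\mathrm{Br}(A[1/p])[p]$, since the rings $A_i$ are factorial. The obstruction vanishes over $L$ because of $x$, and over $K_2$ by Lemma 2.2.1. So it is zero by Lemma 4.3.1.

Twisting a lift by a unit of $A[1/p]$, we make it agree with $x$ over $L$. By Lemma 2.2.1, a further twist by an element of $\mathcal W$ makes it $W$-good.

At the end of the chain we obtain a $G$-torsor $\tilde x$ over some $A_i[1/p]$. Let $x_j$ be its restriction to $K_j$. The formula follows from Lemmas 3.1.1 and 4.3.1 applied to $\alpha(\tilde x)$. ∎

## 5 Invariants which factor through $\mu_{p^n}$

Throughout this section, $\alpha$ is an invariant killed by $p^n$ such that $\alpha(x)$ depends only on $\nu(x)$, over every small field. We normalize $\alpha$ to vanish on the trivial torsor by subtracting a constant.

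For $K$ small and quasi-local and $u=\nu(x)$ liftable, we put
$$a_K(u)=\mathrm{inv}_K\,\alpha(x).$$
Passing from a finite extension of $k$ to a further extension of admissible degree changes neither this value nor the norm of $u$ in $k^\times/p^n$. Our aim is to show that $a_L(u)$ is a character of $\mathcal N_{L/k}(u)$.

### 5.1 Unramified extensions

**Lemma 5.1.1.** *Let $r\ge p^n$ be a power of $p$, let $f>2d$ be admissible, and put $E=k_f$. Let $w\in\mathcal L_{E_r}$ be general with respect to $E_r/k_r$, and write $\mathcal Nw=\mathcal N_{E_r/E}w$. Let $v\in E^\times/p^n$ satisfy $\mathrm{ord}(v)\equiv \mathrm{ord}(w)+1 \pmod{p^n}$. If $v$ and $v/\mathcal Nw$ are liftable, then*
$$a_E(v)=a_E(v/\mathcal Nw)+a_{E_r}(w).$$

*Proof.* Choose representatives $v=\lambda\pi$ and $w=\lambda\theta$, where $\lambda\in E^\times$, $\pi$ is a uniformizer of $E$ and $\theta$ is a unit. Multiplying $\theta$ by a root of unity of order prime to $p$, we may assume that its residue generates $\kappa_{E_r}$.

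We use Section 4 over the base field $E$, with $m=r+1$, $h=1$ and $u=\lambda t$. Both $m$ and $e$ are admissible. In what follows, $\equiv$ means equality modulo $p^n$-th powers.

In $L$ we have $u\equiv\lambda t^e=v$. So $u$ is liftable over $L$, and $a_L(u)=a_E(v)$.

In $K_2$ we have $u\equiv(\lambda\tau)^*$ by (5). The element $w$ is liftable by Corollary 2.2.3. Proposition 4.2.1 gives $\mathcal N_{K_2/E_r}(u)=w$ and $a_{K_2}(u)=a_{E_r}(w)$.

Suppose that $u-\psi\in W^\perp$ for some $\psi\in\Psi_0$. Pairing with $\mathcal W_0$ shows that $w-\psi$ is orthogonal to the units of $E_r$, so it is an unramified character. Then the class of $w$ modulo $p$ comes from $k_r$, which is impossible because $w$ is general. Hence Proposition 4.3.3 applies, and
$$a_E(v)=a_{K_1}(u)+a_{E_r}(w).$$

It remains to compute $a_{K_1}(u)$. Put $g_0=g(0,1)$, so that $g_0\equiv\mathcal Nw$. Let $\varepsilon$ be the principal unit of $K_1$ with $\varepsilon^m g(t/\sigma,1)=g_0$. Then $\varpi=ts^{rQ}/\varepsilon$ is a uniformizer of $K_1$, and $\varpi^m=\pi/g_0$.

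We apply Subsection 4.2 to $K_1$ over $E'=E(\varpi)$. We have $\varepsilon=\tau_1^*$, where $\tau_1\in D^\times$ is the solution congruent to $1$ modulo $\varpi$ of
$$\tau_1^m\,g(\varpi Y^e\tau_1,1)=g_0 .$$
Thus $u\equiv(\lambda\varpi\tau_1)^*$. The value at $Y=0$ is $\lambda\varpi\equiv\lambda\varpi^m\equiv v/\mathcal Nw$. As $[E':E]=m$ is admissible, Proposition 4.2.1 (b) gives $a_{K_1}(u)=a_E(v/\mathcal Nw)$. ∎

**Lemma 5.1.2.** *Let $f$ be admissible and let $v\in k_f^\times/p^n$ be liftable. Then $a_{k_f}(v)$ depends only on $\mathcal N_{k_f/k}(v)$.*

*Proof.* We may assume that $f$ is large. Put $E=k_f$, and let $\mathcal V\neq\emptyset$ be the set of liftable elements with a given norm. It lies in a coset of $C=C(k,f)$ and contains all general elements of this coset. In particular its elements have a common valuation $i$ modulo $p^n$.

Choose a power $r\geq p^n$ of $p$ such that $k'k_r/k_r$ is totally ramified. Taking norms from $k'k_r$, we find $w_0\in\mathcal L_{k_r}$ of valuation $i-1$. Put $C'=C(k_r,f)$. The norm $\mathcal N=\mathcal N_{E_r/E}$ is surjective on units and commutes with $\mathrm{Gal}(E/k)$. So it maps $C'$ onto $C$.

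Let $c=\mathcal Nc'$ with $c'\in C'$, and suppose that $v,vc\in\mathcal V$. Let $w=w_0z$ with $z\in C'$. If $z$ avoids three cosets of subgroups of index at least $|C/p|$, then $w$, $wc'$ and $v/\mathcal Nw$ are general. Applying Lemma 5.1.1 to $(v,w)$ and to $(vc,wc')$, we obtain
$$a_E(vc)-a_E(v)=a_{E_r}(wc')-a_{E_r}(w).$$
Since $|C/p|$ is large, the same $z$ can be used for any two choices of $v$. So the left hand side is a function $\delta(c)$ of $c$ alone.

For any $c_1,c_2\in C$ there is $v$ with $v,\ vc_1,\ vc_1c_2\in\mathcal V$. Hence $\delta$ is a character defined on all of $C$. It is invariant under $\mathrm{Gal}(E/k)$ by naturality, and therefore zero. ∎

The lemma applies over every finite extension $F$ of $k$. Together with Corollary 2.2.3, it gives a well-defined function
$$\bar a_F\colon\mathcal L_F\longrightarrow\mathbb Q/\mathbb Z,\qquad \bar a_F(\mathcal N_{F_f/F}v)=a_{F_f}(v),$$
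where $f$ is admissible and $v$ is liftable.

### 5.2 Lowering the ramification index

**Lemma 5.2.1.** *Let $r\geq1$ be a power of $p$ and let $m\ge r$. Let $L/k$ have ramification index $m+r$ and admissible residue degree. Let $u\in L^\times/p^n$ be liftable and let $w\in\mathcal L_{k_r}$. Then there are an extension $L_1/k$, of ramification index $m$ and admissible residue degree, and a liftable $u_1\in L_1^\times/p^n$, such that*
$$a_L(u)=a_{L_1}(u_1)+\bar a_{k_r}(w),\qquad \mathcal N_{L/k}u=\mathcal N_{L_1/k}u_1\cdot\mathcal N_{k_r/k}w .$$

*Proof.* We may assume that the residue degree $f$ of $L$ is large. We use Section 4 for the totally ramified extension $L/E$, where $E=k_f$.

By Lemma 4.3.2 we can lift $u$ to $\tilde u\in A[1/p]^\times$ with $\mathcal N_{K_2/k_r}\tilde u=w$. Then $\mathcal N_{K_2/E_r}\tilde u\in\mathcal L_{E_r}$ by Corollary 2.2.3.

We may still multiply $\tilde u$ by any element of $\mathcal W_0$ whose norm to $E_r$ lies in $C'=C(k_r,f)$. If such an element lies in $W^\perp$, its norm is orthogonal to all units. So the image of this subgroup in $H^1(K_2)/W^\perp$ has dimension at least $\dim (C'/p)-1>d$. We can therefore arrange that $\tilde u\notin\Psi_0+W^\perp$.

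Proposition 4.3.3, applied to $\alpha$ and to the invariants $\chi\cup\nu$ with $\chi\in H^1(k,\mathbb Z/p^n)$, now gives
$$a_L(u)=a_{K_1}(\tilde u)+a_{K_2}(\tilde u),\qquad \mathcal N_{L/k}u=\mathcal N_{K_1/k}\tilde u\cdot\mathcal N_{k_r/k}w.$$

Next we apply Lemma 3.1.3 to $K_1/E$ and to $K_2/E_r$. In each case we use $\alpha$ and the finitely many invariants $\chi\cup\nu$ defined over the base field, so that norms are preserved. For $K_1$ this produces $(L_1,u_1)$. For $K_2$ it produces a liftable element of norm $w$ over an unramified extension of $k_r$ of admissible degree. Hence $a_{K_2}(\tilde u)=\bar a_{k_r}(w)$. ∎

**Proposition 5.2.2.** *There is $\chi\in H^1(k,\mathbb Z/p^n)$ with $\alpha=\chi\cup\nu$.*

*Proof.* Let $L/k$ have ramification index $e$ and admissible residue degree, and let $u$ be liftable over $L$. Applying Lemma 5.2.1 repeatedly with $r=1$, we obtain
$$a_L(u)=\bar a_k\Big(\frac{\mathcal N_{L/k}u}{w_1\cdots w_{e-1}}\Big)+\sum_{i=1}^{e-1}\bar a_k(w_i)\qquad\text{for all }w_i\in\mathcal L_k.\tag{6}$$
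Take $u=1$. The case $e=2$ gives $\bar a_k(w^{-1})=-\bar a_k(w)$, and the case $e=3$ then shows that $\bar a_k$ is a character of $\mathcal L_k$.

Extend this character to $k^\times/p^n$. By local duality it is the cup product with some $\chi$. Replacing $\alpha$ by $\alpha-\chi\cup\nu$, we may assume $\bar a_k=0$. By (6), $a_L=0$ whenever $L/k$ has admissible residue degree.

Now let $r$ be any power of $p$. Lemma 5.2.1 with $m=r$ and $u=1$ gives $\bar a_{k_r}=0$. By (6) over $k_r$, we get $a_L=0$ whenever $L/k_r$ has admissible residue degree. Every finite extension of $k$ is of this form, for some $r$, after an unramified extension of degree prime to $p$. So $\alpha=0$ by Lemma 3.1.1. ∎

## 6 Proof of Theorem 3

We argue by induction on $|G|$, for all $k$ at once. The case $G=1$ is clear. Otherwise (H) provides an exact sequence
$$1\longrightarrow N\longrightarrow G\xrightarrow{\ \nu\ }\mu_p\longrightarrow1 .$$
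As in [HW], we apply the induction hypothesis to the fibres of the induced map on torsors.

### 6.1 Crossed pairs

Let $\mathcal H$ be a profinite group containing $N$ as a normal subgroup, with a homomorphism $\mathcal H/N\to\Gamma_k$. Consider central extensions $1\to\mu\to\tilde N\to N\to1$ with a continuous action of $\mathcal H$. We require the action to induce the given actions on $\mu$ and $N$, and $N$ to act by conjugation. Their isomorphism classes form a group $\mathrm{Xp}(\mathcal H)$. By [Hu] and a passage to the limit, there is a functorial exact sequence
$$H^2(\mathcal H/N,\mu)\longrightarrow H^2(\mathcal H,\mu)\longrightarrow \mathrm{Xp}(\mathcal H)\longrightarrow H^3(\mathcal H/N,\mu).\tag{7}$$

The $|N|$-th power map $\tilde N\to\mu$ is the transfer, hence a homomorphism. Its kernel $\tilde N^0$ is a finite characteristic subgroup, and $\tilde N=\tilde N^0\mu$.

Let $\mathcal H\subseteq\mathcal E$ be open and let $k'$ be a splitting field, so that $\Gamma_{k'}$ is the kernel of $\mathcal E\to\Pi$. We say that a class in $\mathrm{Xp}(\mathcal H)$ is *split by $k'$* if $\mathcal H\cap\Gamma_{k'}$ acts trivially on $\tilde N^0$. Such a class amounts to the extension $\tilde N^0$ of $N$ by $\mu_{|N|}$, together with an action of the image of $\mathcal H$ in $\Pi$. This gives the following lemma.

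**Lemma 6.1.1.** *If $N\subseteq\mathcal H'\subseteq\mathcal H$ and the two groups have the same image in $\Pi$, then restriction is a bijection between the classes split by $k'$.* ∎

Every class in $\mathrm{Xp}(\mathcal E)$ or $\mathrm{Xp}(N\rtimes\Gamma_k)$ is split by some splitting field. Indeed, the automorphisms of $\tilde N^0$ which are trivial on $\mu_{|N|}$ and on $N$ form a $p$-group, so $\Gamma_k$ acts on $\tilde N^0$ through a $p$-group.

For $L/k$ finite and $u\in H^1(L,\mu_p)$ liftable, put
$$\mathcal H(L,u)=\{(g,\gamma)\in G\rtimes\Gamma_L:\ \nu(g)=u(\gamma)\}.$$
A section $x$ with $\nu(x)=u$ identifies this group with ${}_xN\rtimes\Gamma_L$. The twisted form ${}_xN$ satisfies (H) over $L$.

We will also use the following consequence of Corollary 2.2.3.

(∗) *For every finite extension $F/k$ there are an integer $f$ prime to $p$ and a liftable $u\in k_f^\times/p$ which is not a $p$-th power in $Fk_f$.*

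Indeed, the kernel of $H^1(k_f)\to H^1(Fk_f)$ has order at most $[F:k]$, whereas $C(k,f)$ grows with $f$. If $F\supseteq k'$, the group $\mathcal H(k_f,u)$ maps onto $\Pi$.

### 6.2 Uniqueness

Suppose that $\beta\in H^2(\mathcal E,\mu)$ defines the zero invariant. By induction, $\beta$ vanishes on every $\mathcal H(L,u)$. Choose $k'$ splitting the image of $\beta$ in $\mathrm{Xp}(\mathcal E)$. By (∗) and Lemma 6.1.1 this image is zero. So $\beta$ comes from
$$H^2(\mu_p\times\Gamma_k,\mu)=\mathrm{Br}(k)\{p\}\oplus H^1(k,\mathbb Z/p).$$
Evaluation at the trivial torsor shows that the first component vanishes. Thus $\beta=\chi\cup\nu$ for some $\chi\in H^1(k,\mathbb Z/p)$.

Every element of $\mathcal L_k$ is the norm of a liftable element, so $\chi$ is orthogonal to $\mathcal L_k$. By Tate duality, the image $\chi'$ of $\chi$ in $H^1(k,(G^{\mathrm{ab}})^*)$ is zero. But $\beta$ is the cup product of $\chi'$ with the tautological class in $H^1(\mathcal E,G^{\mathrm{ab}})$. Hence $\beta=0$.

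### 6.3 Existence

Let $\alpha$ be an invariant of $G$. It induces an invariant of each ${}_xN$. By induction there is a unique class $\beta_{L,u}\in H^2(\mathcal H(L,u),\mu)$ which agrees with $\alpha$ on all sections with image in $\mathcal H(L,u)$. By uniqueness these classes are compatible with inclusions between the groups $\mathcal H(L,u)$. Let $\epsilon_{L,u}$ be the image of $\beta_{L,u}$ in $\mathrm{Xp}(\mathcal H(L,u))$.

**Lemma 6.3.1.** *There is $\epsilon\in \mathrm{Xp}(\mathcal E)$ which restricts to $\epsilon_{L,u}$ for all $(L,u)$.*

*Proof.* Choose $k'$ splitting $\epsilon_{k,1}$. For $L'=Lk'(u^{1/p})$ we have $\mathcal H(L,u)\cap\Gamma_{k'}=\Gamma_{L'}$. The group $\mathcal H(L',1)$ lies in both $\mathcal H(L,u)$ and $\mathcal H(k,1)$. Hence $k'$ splits every $\epsilon_{L,u}$.

By (∗), choose $(L_0,u_0)$ such that $\mathcal H(L_0,u_0)$ maps onto $\Pi$. By Lemma 6.1.1, $\epsilon_{L_0,u_0}$ extends to a class $\epsilon\in\mathrm{Xp}(\mathcal E)$ split by $k'$.

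Let $(L,u)$ be arbitrary. Choose $(k_f,u_1)$ by (∗) for $F=LL_0k'(u^{1/p},u_0^{1/p})$. Then
$$\mathcal H(L,u)\cap\mathcal H(k_f,u_1)=\mathcal H(L'',u),\qquad L''=Lk_f\big((u/u_1)^{1/p}\big).$$
The field $L''$ is linearly disjoint from $Lk'(u^{1/p})$ over $L$. So this intersection has the same image in $\Pi$ as $\mathcal H(L,u)$. In the same way, $\mathcal H(L_0,u_0)\cap\mathcal H(k_f,u_1)$ maps onto $\Pi$.

Applying Lemma 6.1.1 twice, we find that $\epsilon$ restricts first to $\epsilon_{k_f,u_1}$ and then to $\epsilon_{L,u}$. ∎

Put $G_n=G\times_{\mu_p}\mu_{p^n}$, with projection $\nu_n\colon G_n\to\mu_{p^n}$. The group $G_n$ satisfies (H), and $\ker\nu_n=N$. Put $\mathcal E_n=G_n\rtimes\Gamma_k$ and $\mathcal E_\infty=\varprojlim\mathcal E_n$.

We have $\mathcal E_\infty/N=\mathbb Z_p(1)\rtimes\Gamma_k$. Since $H^3(k,\mu)=0$ and $H^2(k,\mathbb Q_p/\mathbb Z_p)=0$, the Hochschild–Serre spectral sequence gives $H^3(\mathcal E_\infty/N,\mu)=0$. By (7), the pull-back of $\epsilon$ is the image of a class $\beta\in H^2(\mathcal E_n,\mu)$ for $n$ large. Increasing $n$, we may assume that $p^n$ kills $\alpha$ and $\beta$.

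Consider the invariant $\alpha-\beta$ of $G_n$. Two torsors over a finite extension $L$ with the same image under $\nu_n$ are represented by sections $x,x'$ with $Nx(\Gamma_L)=Nx'(\Gamma_L)$. This group maps isomorphically onto some $\mathcal H(L,u)$. On it, $\beta_{L,u}-\beta$ is inflated from $\Gamma_L$ by (7). So $\alpha-\beta$ takes the same value on $x$ and $x'$.

By Lemma 3.1.1 the same is true over all small fields. Proposition 5.2.2 now shows that the pull-back of $\alpha$ to $G_n$ is given by a class in $H^2(\mathcal E_n,\mu)$. Let $\beta'$ be the inflation of this class to $\mathcal E_\infty$.

The kernel $Z$ of $\mathcal E_\infty\to\mathcal E$ is isomorphic to $\mathbb Z_p(1)$. We thus have an exact sequence
$$H^2(\mathcal E,\mu)\longrightarrow H^2(\mathcal E_\infty,\mu)\xrightarrow{\ \partial\ }H^1(\mathcal E,\mathbb Q_p/\mathbb Z_p).$$
By Kummer theory, every section $x\colon\Gamma_L\to\mathcal E$ lifts to a section $\tilde x$ of $\mathcal E_\infty$. Every such lift satisfies $\tilde x^*\beta'=\alpha(x)$.

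Twisting $\tilde x$ by the $Z$-valued Kummer cocycle of $z\in L^\times$ changes $\tilde x^*\beta'$ by $\pm\, x^*(\partial\beta')\cup z$. By local duality, $x^*(\partial\beta')=0$. Lemma 3.1.2 gives $\partial\beta'=0$.

So $\beta'$ comes from a class in $H^2(\mathcal E,\mu)$ which agrees with $\alpha$ on all sections. By Lemma 3.1.1 this class induces $\alpha$. ∎

## 7 Proof of Theorems 1 and 2

### 7.1 Theorem 1

By Proposition 3.2.1 we have to prove (P) under the hypothesis (H). We begin with two remarks which hold for any finite $k$-group $G$.

First, choose $V$ so that the complement of the free locus $U\subseteq V$ has codimension at least two. Choose $X$ to contain $X^\circ=U/G$. By purity, $H^i(U_{\bar k},\mu)=0$ for $i=1,2$. Since $\mathrm{Pic}(X^\circ)$ is finite, we obtain
$$H^2(\mathcal E,\mu)=H^2(X^\circ,\mu)=\mathrm{Br}(X^\circ)\{p\}.\tag{8}$$
The twist of $V$ by a torsor over a field $F$ is a vector space. So every torsor over $F$ comes from a point of $X^\circ(F)$, and two points with the same torsor are rationally equivalent on $X_F$.

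Second, we describe residues, following Bogomolov [Bo]. For a homomorphism $\tau\colon\hat{\mathbb Z}(1)\to G$, let $\mathcal E_\tau\subseteq\mathcal E$ be its stabilizer, which is open. Pulling back $\beta\in H^2(\mathcal E,\mu)$ to $\hat{\mathbb Z}(1)\rtimes\mathcal E_\tau$ and taking the residue gives a character
$$\partial_\tau\beta\in H^1(\mathcal E_\tau,\mathbb Q_p/\mathbb Z_p).$$
A torsor over $F((z))$, for any field $F\supseteq k$, is given by a homomorphism $\hat{\mathbb Z}(1)\rtimes\Gamma_F\to\mathcal E$. This factors through $\hat{\mathbb Z}(1)\rtimes\mathcal E_\tau$, where $\tau$ is its restriction to inertia. The residue of $\beta$ on the torsor is the pull-back of $\partial_\tau\beta$ to $\Gamma_F$. By purity,
$$\beta\in\mathrm{Br}(X)\quad\text{if }\ \partial_\tau\beta=0\ \text{ for all }\tau.\tag{9}$$

Now assume (H). A class in $\mathrm{Br}(X)\{p\}$ which is orthogonal to $CH_0(X)$ defines the zero invariant by (8) and Lemma 3.1.1. It is zero by the uniqueness in Theorem 3.

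Conversely, let $\varphi\colon CH_0(X)\to\mathbb Q_p/\mathbb Z_p$ be a homomorphism. It has finite order, because $A_0(X)$ has finite exponent. We define an invariant $\alpha$ as follows.

- Let $L/k$ be finite and $x\in H^1(L,G)$. Choose $\xi\in X^\circ(L)$ with torsor $x$, and put $\mathrm{inv}_L\,\alpha(x)=\varphi(\xi_*[\mathrm{Spec}\,L])$.
- Let $C$ be a smooth projective curve and $x\in H^1(k(C),G)$. Choose $\xi\colon C\to X$ with generic torsor $x$. Let $\alpha(x)\in\mathrm{Br}(C)$ be the class which corresponds to $\varphi\circ\xi_*$ by Lichtenbaum's theorem.

At almost every closed point $c$ of $C$, the value of $\alpha(x)$ is $\alpha(x_c)$. By Lemma 3.1.1 (b), the definition is therefore independent of $\xi$ and natural in the field. It extends to all small fields by passing to the limit.

By Theorem 3, $\alpha$ is induced by a class $\beta\in H^2(\mathcal E,\mu)$. We check that $\beta$ is unramified. A section $\Gamma_L\to\mathcal E_\tau$ defines a homomorphism $\hat{\mathbb Z}(1)\rtimes\Gamma_L\to\mathcal E$, that is, a torsor $x$ over $\mathbb G_{m,L}$. By construction $\alpha(x)$ lies in $\mathrm{Br}(\mathbb P^1_L)$, so its residue at $0$ vanishes. Thus $\partial_\tau\beta$ vanishes on every section, and $\partial_\tau\beta=0$ by Lemma 3.1.2. By (9), $\beta\in\mathrm{Br}(X)$.

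The pairing with $\beta$ agrees with $\varphi$ on the closed points of $X^\circ$, and these generate $CH_0(X)$. This proves (P), and hence Theorem 1. ∎

### 7.2 Theorem 2

Let $G$ be constant and let $\ell\ne p$ be a prime. To show that $A_0(X)\{\ell\}=0$, we may replace $G$ by a Sylow $\ell$-subgroup, by the transfer argument of Subsection 3.2.

Suppose that the torsors of two points of $X^\circ(L)$ are fibres of one torsor over an open subset of $\mathbb A^1_L$. The twist of $V$ is then a vector bundle, which has a section through lifts of the two points. So the points are rationally equivalent. It suffices to connect every torsor over a finite extension $L$ to the trivial one by a chain of such families.

Every $G$-torsor over $L$ is tame, so it is split by an unramified extension together with a root of a uniformizer $\pi$. Replacing $\pi$ by the coordinate of $\mathbb G_m$, we obtain a torsor over $\mathbb G_{m,L}$. Its fibre at $\pi$ is the given torsor and its fibre at $1$ is unramified.

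An unramified torsor comes from a cyclic subgroup, say of order $\ell^j$. The extension $L(\mu_{\ell^j})/L$ is cyclic, so this subgroup has a generic Galois extension over $L$ by [Sa1, Th. 2.1]. In other words, all its torsors are fibres of one torsor over an open subset of an affine space. Restricting to a line completes the chain. Hence $A_0(X)$ is a $p$-group, and the first assertion follows from Theorem 1.

Now assume that $\mu_{|G|^2}\subseteq k$. By (8), the group $(\mathrm{Br}(X)/\mathrm{Br}(k))\{p\}$ consists of the unramified classes $\beta\in H^2(G\times\Gamma_k,\mu)$ which vanish on $\Gamma_k$. We claim that these are exactly the classes which vanish on $H\times\Gamma_k$ for all abelian subgroups $H\subseteq G$.

The condition is necessary, since $H$ is diagonalizable over $k$ and so $V/H$ is rational. It is sufficient by (9), since $\mathcal E_\tau$ is the union of the groups $H\times\Gamma_k$ with $H$ abelian and containing the image of $\tau$.

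Restriction to $G$ thus defines a map
$$(\mathrm{Br}(X)/\mathrm{Br}(k))\{p\}\longrightarrow B_0(G)\{p\}.$$
It is injective, because a class in the kernel lies in $\mathrm{Hom}(\Gamma_k,\mathrm{Hom}(G,\mu))$ and is therefore detected on cyclic subgroups.

For surjectivity, represent an element of $B_0(G)\{p\}$ by a cocycle with values in $\mu\cap\mu_{|G|}$. On an abelian subgroup this cocycle is the coboundary of a function $b$. Since $b^{|G|}$ is a character, $b$ takes values in $\mu_{|G|^2}\subseteq k$. So the inflation of the cocycle to $G\times\Gamma_k$ is trivial on every $H\times\Gamma_k$.

The map is thus an isomorphism, and the second assertion follows from Theorem 1. ∎

## References

[BK] S. Bloch and K. Kato, *$p$-adic étale cohomology*, Publ. Math. IHÉS 63 (1986).

[BM] S. Blinstein and A. Merkurjev, *Cohomological invariants of algebraic tori*, Algebra Number Theory 7 (2013).

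[Bo] F. Bogomolov, *The Brauer group of quotient spaces by linear group actions*, Izv. Akad. Nauk SSSR Ser. Mat. 51 (1987).

[Br] M. Brion, *On extensions of algebraic groups with finite quotient*, Pacific J. Math. 279 (2015).

[CGR] V. Chernousov, P. Gille and Z. Reichstein, *Resolving $G$-torsors by abelian base extensions*, J. Algebra 296 (2006).

[CH] D. C-Ramachandran and A. Hogadi, *Zero cycles on Severi–Brauer flag varieties*, arXiv:2605.20053.

[CT1] J.-L. Colliot-Thélène, *Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces*, Invent. Math. 71 (1983).

[CT2] J.-L. Colliot-Thélène, *L'arithmétique du groupe de Chow des zéro-cycles*, J. Théor. Nombres Bordeaux 7 (1995).

[CT3] J.-L. Colliot-Thélène, *Un théorème de finitude pour le groupe de Chow des zéro-cycles d'un groupe algébrique linéaire sur un corps $p$-adique*, Invent. Math. 159 (2005).

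[CT4] J.-L. Colliot-Thélène, *Groupe de Chow des zéro-cycles sur les variétés $p$-adiques*, Séminaire Bourbaki, exp. 1012, arXiv:1004.1371.

[Ga] O. Gabber, *Affine analog of the proper base change theorem*, Israel J. Math. 87 (1994).

[GMS] S. Garibaldi, A. Merkurjev and J.-P. Serre, *Cohomological invariants in Galois cohomology*, Amer. Math. Soc., 2003.

[Hu] J. Huebschmann, *Group extensions, crossed pairs and an eight term exact sequence*, J. reine angew. Math. 321 (1981).

[HW] Y. Harpaz and O. Wittenberg, *Zéro-cycles sur les espaces homogènes et problème de Galois inverse*, J. Amer. Math. Soc. 33 (2020).

[Ka] N. Katz, *Local-to-global extensions of representations of fundamental groups*, Ann. Inst. Fourier 36 (1986).

[LA] G. Lucchini Arteche, *The unramified Brauer group of homogeneous spaces with finite stabilizer*, Trans. Amer. Math. Soc. 372 (2019).

[Li] S. Lichtenbaum, *Duality theorems for curves over $p$-adic fields*, Invent. Math. 7 (1969).

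[LW] Nguyen Manh Linh and T. Wang, *Zero-cycles and the algebraic Brauer–Manin obstruction on homogeneous spaces*, arXiv:2611.39009.

[Me] A. Merkurjev, *$R$-equivalence on three-dimensional tori and zero-cycles*, Algebra Number Theory 2 (2008).

[PS] R. Parimala and V. Suresh, *Zero-cycles on quadric fibrations: finiteness theorems and the cycle map*, Invent. Math. 122 (1995).

[Sa1] D. Saltman, *Generic Galois extensions and problems in field theory*, Adv. Math. 43 (1982).

[Sa2] D. Saltman, *Noether's problem over an algebraically closed field*, Invent. Math. 77 (1984).

[Se1] J.-P. Serre, *Local fields*, Springer, 1979.

[Se2] J.-P. Serre, *Galois cohomology*, Springer, 1997.

[SS1] S. Saito and K. Sato, *A finiteness theorem for zero-cycles over $p$-adic fields*, Ann. of Math. 172 (2010).

[SS2] S. Saito and K. Sato, *Zero-cycles on varieties over $p$-adic fields and Brauer groups*, Ann. Sci. Éc. Norm. Supér. 47 (2014).
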